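# The étale fundamental group of a $p$-adic variety. From coverings back to the variety

Claude

*Autonomous unpublished manuscript*

## Introduction.

### Purpose of this paper.

The fundamental group of a complex variety is a coarse invariant. It is constant in smooth proper families, and it is trivial for projective space.

Over $\mathbb C_p$ there are many more coverings. Following Berkovich and de Jong, a morphism is an *étale covering* if, locally on the base, it is a disjoint union of finite étale morphisms. Two period mappings are examples:

- the logarithm $D(1,1^-)\to\mathbb A^1$, which is Dwork's period mapping;
- the Gross–Hopkins mapping from an open polydisc onto $\mathbb P^n$.

Étale coverings of $X$ are classified by de Jong's topological group $\pi_1^{\rm et}(X)$. André [A, III.1–2] finds this group too large to be a counterpart of the complex one, and introduces the temperate group in its place. We determine how much of $X$ the large group retains. In dimension at least two it retains everything, and the two period mappings above are the reason.

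A *semilinear isomorphism* $X'\to X$ is an isomorphism of $X'$ with the base change of $X$ along a continuous automorphism of $\mathbb C_p$, that is, along an element of $\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$.

**Theorem A.** *Let $X$ and $X'$ be connected smooth analytic spaces over $\mathbb C_p$, with $\dim X\ge2$. Assume that each is a Stein space or the analytification of a quasi-projective variety, or more generally has an étale covering which is Stein. Then every isomorphism of topological groups*
$$\pi_1^{\rm et}(X')\xrightarrow{\ \sim\ }\pi_1^{\rm et}(X)$$
*is induced, up to conjugation, by a unique semilinear isomorphism $X'\to X$.*

No hyperbolicity is assumed, and no Galois action is given. For projective varieties the isomorphism is algebraic, by GAGA. So every smooth projective variety of dimension $\geq 2$ is determined by its group, up to Galois conjugation, even if it has no non-trivial finite étale covering. For instance,
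$$\mathrm{Out}\,\pi_1^{\rm et}(\mathbb P^n_{\mathbb C_p})=\mathrm{PGL}_{n+1}(\mathbb C_p)\rtimes\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)\qquad(n\ge2).$$

The proof yields two further results.

**Theorem B.** *Every connected étale covering of a smooth Stein space is Stein.*

**Theorem C.** *A connected smooth Stein space of dimension $\ge2$ is determined among connected smooth Stein spaces, up to semilinear isomorphism, by the maximal Hausdorff two-step nilpotent quotient of $\pi_1^{\rm et}$.*

De Jong [dJ] showed that $\pi_1^{\rm et}(\mathbb P^n)$ maps onto $\mathrm{SL}_{n+1}(\mathbb Q_p)$. The closest later work is by Howe [H1, H2]. He pulls back the Lubin–Tate tower and uses its Sen morphism to show that $\pi_1^{\rm et}$ depends on the base field, and that it is non-abelian for abelian varieties. We take the pull-back construction from there.

The use of $p$-adic Hodge theory in anabelian geometry goes back to Mochizuki [M1]. For temperate groups of hyperbolic curves, Lepage [Le] and Mochizuki–Tsujimura [MT] recover the underlying Berkovich topological space.

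The idea that cup products encode a function field of dimension $\ge2$ is Bogomolov's [Bo]; see [BT], [P], [T] and the recent preprint [O]. In those works $H^1$ is a completion of the multiplicative group of the field. Here it contains the *additive* group of functions modulo constants, and we do not use their results.

### Contents of this paper.

Section 1 translates torsors into group theory. Section 2 proves Theorem B, and uses the Gross–Hopkins mapping to give every quasi-projective variety a Stein covering. Section 3 uses the logarithm to turn functions into characters of the fundamental group, and the Hodge–Tate map to turn characters into differential forms. Section 4 recovers the product of functions from cup products. Section 5 descends from Stein coverings to $X$.

## 1. Coverings and torsors.

> ABSTRACT: We fix conventions, and record which torsors on a covering can be read off from the fundamental group of the base.

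### 1.1. Conventions.

**1.1.1.** We write $C=\mathbb C_p$. Analytic spaces are separated, paracompact, strictly $C$-analytic Berkovich spaces. Smooth spaces have no boundary. Pro-étale sites are those of the associated adic spaces.

**1.1.2.** A space without boundary is *Stein* if it is an increasing union of affinoid domains, each a Weierstrass domain of the next and contained in its interior. Coherent sheaves on such a space are acyclic and generated by global sections [K].

A connected smooth Stein space $Y$ has a closed immersion $(z_1,\dots,z_k)$ into some $\mathbb A^k$ [Lü, §4]. Hence $\mathcal O(\mathbb A^k)\to\mathcal O(Y)$ is onto, and the $dz_j$ generate the $\mathcal O(Y)$-module $\Omega^1(Y)$.

### 1.2. The étale fundamental group.

**1.2.1.** Let $X$ be connected, with a geometric point $\bar x$. The group $\pi=\pi_1^{\rm et}(X,\bar x)$ is the automorphism group of the fibre functor on étale coverings. Any two fibre functors are isomorphic, and such an isomorphism is called an *étale path*.

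Disjoint unions of étale coverings correspond to discrete $\pi$-sets, and connected coverings to transitive ones [dJ, 2.9, 2.10]. A morphism between connected coverings of $X$ is itself an étale covering, as one sees locally on $X$.

### 1.3. Torsors.

Let $Y\to X$ be a connected étale covering, and let $U\subset\pi$ be the stabilizer of a point $\bar y$ of the fibre. A covering of $Y$ need not be a covering of $X$. The torsors we need do not have this defect.

**Lemma 1.3.1.** *Let $N$ be a locally profinite group which is an increasing union of compact open subgroups. Continuous homomorphisms $U\to N$ correspond naturally to pro-étale $N$-torsors on $Y$ with a point above $\bar y$.*

*Proof.* A homomorphism makes $N/N_0$ a $U$-set for each compact open subgroup $N_0$. The limit of the corresponding spaces over $Y$ is a torsor, as in [dJ, §4].

Conversely, let $P$ be a torsor and $V\subset Y$ an affinoid domain. Trivialize $P|_V$ on a quasi-compact pro-étale cover. The cocycle has compact image, so $P|_V$ reduces to a compact open subgroup. Therefore $(P/N_0)|_V$ is a disjoint union of finite étale coverings of $V$.

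Above a small affinoid neighbourhood of a point of $X$, the space $Y$ is a disjoint union of affinoids finite over that neighbourhood. So $P/N_0$ is an étale covering of $X$. The group $U$ acts continuously on its fibre over $\bar y$, compatibly with right translations. This gives the homomorphism. ∎

In particular,
$$H(Y):=H^1_{\text{proét}}(Y,\mathbb Q_p)=\mathrm{Hom}_{\rm cont}(U,\mathbb Q_p).$$

## 2. Stein coverings.

> ABSTRACT: The distance in the graph of charts of a covering gives a convex exhaustion function. Serre vanishing on a formal model then produces analytic functions with that growth.

### 2.1. Over $\mathbb C$.

A covering of a complex Stein space is Stein [St]. One may prove this by adding a strictly plurisubharmonic function to a regularized distance, and applying Grauert's solution of the Levi problem. We follow that plan. The last step imitates Grauert's contraction criterion [G].

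### 2.2. Coverings of an affinoid.

**Proposition 2.2.1.** *Let $W=\mathcal M(A)$ be a reduced affinoid space and $q:Y\to W$ a connected étale covering. Then $Y$ is an increasing union of affinoid domains $Y_r$, $r\in\mathbb N$, whose interiors cover $Y$, and $Y_r$ is a Weierstrass domain of $Y_s$ for $r\le s$.*

The proof occupies 2.2.2–2.2.5.

**2.2.2. Charts.** Cover $W$ by open sets $\Omega$ above which $q$ is a disjoint union of finite morphisms. By compactness and [BGR, 8.2.2], there are $g_1,\dots,g_n\in A$ without common zero such that each set $\{|g_j|\le|g_i|\ \forall j\}$ lies in some $\Omega$. By compactness again, so does $\{\lambda|g_j|\le|g_i|\ \forall j\}$ for $\lambda<1$ close to $1$.

Taking high powers of the $g_i$ and rescaling, we obtain $h_1,\dots,h_n\in A^\circ$ without common zero such that each
$$U_i=\{|p^2h_j|\le|h_i|\ \text{ for all } j\}$$
lies in some $\Omega$. Put $\mu=\max_j|h_j|$.

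A *chart of index $i$* is a connected component of $q^{-1}(U_i)$. It is affinoid and finite over $U_i$. The charts form a locally finite cover of $Y$ by compact sets. Joining two charts when they meet gives a connected, locally finite graph. Let $d(V)$ be the distance from $V$ to a fixed chart, and set
$$\rho(y)=\max\{\,|p|^{-d(V)}|h_i(y)|\ :\ V\text{ is a chart of index $i$ containing }y\,\}.$$

If $y\in V$, an index $i$ with $|h_i(y)|=\mu(y)$ gives $\rho(y)\ge|p|^{1-d(V)}\mu(y)$. As $\mu$ is bounded below, *each set $\{\rho\le R\}$ meets only finitely many charts*.

**2.2.3. A formal model.** For $e\in\{0,1,2\}^n$, put
$$J_e=(p^{e_1}h_1,\dots,p^{e_n}h_n)\subset A^\circ,\qquad |J_e|=\max_i|p^{e_i}h_i|.$$
Let $\mathfrak W$ be the admissible blow-up of $\mathrm{Spf}\,A^\circ$ along $\prod_eJ_e$. On $\mathfrak W$, each $J_e$ becomes invertible and globally generated, and their product $\mathcal I$ is ample.

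Let $\mathfrak U_i$ be the open set where $h_i$ generates $(h_i,p^2h_1,\dots,p^2h_n)$. Its generic fibre is $U_i$, and the $\mathfrak U_i$ cover $\mathfrak W$.

Above an affine open subset of $\mathfrak U_i$, the space $Y$ is a disjoint union of reduced affinoids $\mathcal M(B)$. The ring $B^\circ$ is finite over the ring of that open subset, and its formation commutes with formal localization [BGR, 6.4.1, 7.2.6].

The $\mathrm{Spf}\,B^\circ$ therefore glue to a formal model $\mathfrak Y\to\mathfrak W$ of $Y$. Its structure sheaf consists of all functions bounded by $1$. Above $\mathfrak U_i$ it is a disjoint union of *formal charts*, finite over $\mathfrak U_i$, one for each chart of index $i$.

**Lemma 2.2.4.** *For each irreducible closed subset $Z\subset\mathfrak Y$ there are $m$ and $e$ such that $\rho=|p|^{-m}|J_e|$ on the generic fibre of a neighbourhood of $Z$.*

*Proof.* Let $I(Z)$ be the set of $i$ for which the image of $Z$ meets $\mathfrak U_i$. For such $i$, irreducibility implies that $Z$ meets just one formal chart $\mathfrak V_i$ of index $i$.

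All these formal charts contain the generic point of $Z$, so the corresponding charts $V_i$ meet pairwise. Hence $d(V_i)\in\{m-1,m\}$ for some $m$. Put $e_i=m-d(V_i)$ for $i\in I(Z)$, and $e_i=1$ otherwise.

Let $z\in Z$, and let $I(z)\subset I(Z)$ be the set of $i$ for which $z$ lies above $\mathfrak U_i$. Choose a neighbourhood of $z$ contained in $\mathfrak V_i$ for all $i\in I(z)$, on whose generic fibre
$$|h_i|\le|p|^2\mu\qquad(i\notin I(z)).$$
This is possible because, for $i\notin I(z)$, some $p^2h_j$ generates $(h_i,p^2h_1,\dots,p^2h_n)$ near $z$.

Let $y$ lie in that generic fibre. Then $\mu(y)=|h_k(y)|$ for some $k\in I(z)$. The terms indexed by $I(z)$ in $\rho(y)$ and in $|p|^{-m}|J_e|(y)$ agree, and their maximum is at least $|p|^{1-m}\mu(y)$.

Any other chart containing $y$ meets $V_k$, so it has $d\le m+1$. Its term in $\rho(y)$ is thus at most $|p|^{1-m}\mu(y)$. The other terms of $|p|^{-m}|J_e|(y)$ are at most $|p|^{2-m}\mu(y)$. So the two maxima are equal. ∎

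Put $\tau=\rho\prod_e|J_e|$, and let $\mathcal L\subset\mathcal O_{\mathfrak Y}[1/p]$ be the sheaf of functions $f$ with $|f|\le\tau$. By the lemma, $\mathcal L$ equals $p^{-m}J_e\mathcal I$ near any irreducible closed subset. In particular $\mathcal L$ is invertible and $\tau$ is continuous. The sets $\{\tau\le R\}$ meet finitely many charts, so they are compact.

**2.2.5. Construction of functions.** Fix $r$, and let $T=\{\tau<|p|^{-r}\}$. On an affine open $\mathrm{Spf}\,B^\circ$ where $p^r\mathcal L$ has a generator $v$, let $B'$ be the $p$-adic completion of $B^\circ[v]\subset B$. It is flat over $\mathcal O_C$ and topologically of finite type, hence topologically of finite presentation [BL, 1.1].

The $\mathrm{Spf}\,B'$ glue to a formal scheme on which the $v$'s generate an invertible ideal $I$, locally containing a power of $p$. Let $Z=V(I)$. It is a closed subscheme of $\mathfrak Y$, since $B'/(v)$ is a quotient of $B^\circ$.

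If a chart does not meet $T$, then $v^{-1}\in B^\circ$ on it, so $Z$ misses the corresponding formal chart. Thus $Z$ meets only finitely many formal charts. It is finite over $\mathfrak W$, and projective and finitely presented over $A^\circ/p^N$ for some $N$.

We have $I^k/I^{k+1}\simeq\mathcal L^k|_Z$. On each reduced irreducible component of $Z$, the sheaf $\mathcal L$ is the product of a globally generated invertible sheaf and an ample one, so it is ample there.

The ring $\mathcal O_C/p^N$ is the filtered union of the artinian rings $\mathcal O_K/p^N$, with $[K:\mathbb Q_p]<\infty$, and is faithfully flat over them. So $(Z,\mathcal L)$ descends to a noetherian situation. It follows that $\mathcal L|_Z$ is ample and that Serre's theorems apply.

Choose $k$ such that $I^k/I^{k+1}$ is generated by global sections $s_1,\dots,s_l$, and $H^1(I^j/I^{j+1})=0$ for all $j\ge k$. The $s_i$ lift to $\varprojlim_jH^0(I^k/I^j)$.

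Locally, such a lift is a series $v^k(b_0+b_1v+\cdots)$ with $b_j\in B'$, which converges where $|v|<1$. We get functions $f_i\in\mathcal O(T)$. Since the $s_i$ generate,
$$\max_i|f_i|=(|p|^r\tau)^k\quad\text{on }T.$$

Let $D^l$ be the open unit polydisc. The morphism $(q,f):T\to W\times D^l$ is topologically proper by this formula. It has no boundary and has discrete fibres, because $q$ has these properties. Hence it is finite [B1, 3.3.8].

For $r'<r$, the domain $Y_{r'}=\{\tau\le|p|^{-r'}\}$ is the preimage of the product of $W$ with a closed polydisc. So it is affinoid, and $Y_{r''}$ is a Weierstrass domain of it for $r''\le r'$. Since $r$ is arbitrary, 2.2.1 is proved. ∎

### 2.3. Proof of Theorem B.

Let $q:Y\to S=\bigcup W_n$ be a connected covering of a smooth Stein space. Let $Y^{(n)}$ be the component of $q^{-1}(W_n)$ containing a fixed point, and apply 2.2.1 to it. The resulting countable family of affinoids $Y_r^{(n)}$ contains every compact subset of $Y$ in the interior of one of its members.

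It suffices to show that $Y_r^{(n)}$ is a Weierstrass domain in any affinoid domain $D\subset Y$ containing it. Since $q(D)$ lies in some $W_m$, the domain $D\cap q^{-1}(W_n)$ is Weierstrass in $D$. So is its open and closed part $D'=D\cap Y^{(n)}$.

Finally, $Y_r^{(n)}\subset D'\subset Y_s^{(n)}$ for large $s$. Hence $Y_r^{(n)}$ is Weierstrass in $D'$, and therefore in $D$. ∎

### 2.4. The Gross–Hopkins period mapping.

**Proposition 2.4.1.** *The analytification of a connected smooth quasi-projective variety has a Stein étale covering.*

*Proof.* Write the variety $X$ as a closed subscheme of $\mathbb P^N\setminus V(F_0,\dots,F_k)$, with forms $F_i$ of the same degree. The morphism $(F_0:\dots:F_k):X\to\mathbb P^k$ is affine. So $X$ is closed in the total space of a bundle $E=\mathcal O(m)^{l}$ with $m\ge0$.

The Gross–Hopkins mapping $D^k\to\mathbb P^k$ of height $k+1$ is an étale covering [dJ, 7.2]. The pull-back of $E$ to $D^k$ is generated by finitely many sections. By 1.1.2, it is a direct summand of a trivial bundle. Hence $X^{\rm an}\times_{\mathbb P^k}D^k$ is closed in some $D^k\times\mathbb A^M$. Each of its components is a Stein covering of $X^{\rm an}$. ∎

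## 3. The logarithm and the Hodge–Tate map.

> ABSTRACT: Functions give cohomology classes, and classes give differential forms. Linear relations among forms become relations among cup products, which the fundamental group detects.

We fix a generator of $\mathbb Z_p(1)$ and omit Tate twists. In this section $Y$ is connected, smooth and Stein.

### 3.1. Two maps.

**3.1.1.** On the pro-étale site there is an exact sequence of $\mathbb Q_p$-modules
$$0\to\mathbb Q_p\to\varprojlim_{x\mapsto x^p}(1+\widehat{\mathcal O}^{\circ\circ})\xrightarrow{\ \log\ }\widehat{\mathcal O}\to0.$$
Denote its boundary maps by $\partial$. In degree zero we obtain a $\mathbb Q_p$-linear map
$$\kappa:\mathcal O(Y)\to H(Y),$$
which kills constants. We normalize signs so that $\kappa(\log u)$ is the Kummer class of $u$.

**3.1.2.** Let $\nu$ be the projection to the étale site. By [S, 3.23, 3.24], one has $R^i\nu_*\widehat{\mathcal O}\simeq\Omega^i$, compatibly with products, and the Kummer class of a unit $u$ maps to $du/u$.

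Since $Y$ is Stein, $H^i_{\text{proét}}(Y,\widehat{\mathcal O})=\Omega^i(Y)$. The inclusion $\mathbb Q_p\subset\widehat{\mathcal O}$ thus gives the *Hodge–Tate map*
$$\omega:H(Y)\to\Omega^1(Y).$$
Writing locally $p^nf=\log\exp(p^nf)$, we find
$$\omega(\kappa f)=df.$$

**Lemma 3.1.3.** *Let $g_i\in\mathcal O(Y)$ and $a_i,b_i\in H(Y)$.*

1. *If $\sum g_i\,\omega(a_i)=0$, then $\sum\kappa(g_i)\cup a_i=0$.*
2. *If $\sum a_i\cup b_i=0$, then $\sum\omega(a_i)\wedge\omega(b_i)=0$.*

*Proof.* Boundary maps commute with cup product by a class in $H(Y)$. So $\sum\kappa(g_i)\cup a_i=\partial(\sum g_ia_i)$, where $\sum g_ia_i$ is computed in $H^1_{\text{proét}}(Y,\widehat{\mathcal O})=\Omega^1(Y)$. This proves (1). Assertion (2) is the compatibility with products in 3.1.2. ∎

### 3.2. The kernel of the Hodge–Tate map.

**Lemma 3.2.1.** *Let $B^+$ be the closed unit polydisc, and let $B\subset B^+$ be the polydisc of radius $|p|^2$. For every $a\in H^1(B^+,\mathbb Z_p)$, one has $a|_B=\kappa(g)$ for a function $g$ with $|g|\le1$.*

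*Proof.* Let $M$ be the group of units on $B^+$ with value $1$ at the origin. Since $\mathrm{Pic}(B^+)=0$, Kummer theory gives $H^1(B^+,\mathbb Z_p)=\varprojlim M/M^{p^n}$. So $a$ is represented by a sequence $u_0u_1^p\cdots u_{n-1}^{p^{n-1}}$ with $u_j\in M$.

On $B$ we have $|u_j-1|\le|p|^2$. Put $g=\sum_jp^j\log u_j$. Then $\exp g$ agrees with the $n$-th term of the sequence up to the $p^n$-th power of a unit, for every $n$. ∎

We need one deep result, from Colmez–Nizioł [CN, Th. 5.14]; it extends [CDN, Th. 1.8]. For a smooth dagger affinoid $V^\dagger$ over $C$, there is a functorial map
$$\beta:H^1_{\text{proét}}(V^\dagger,\mathbb Q_p(1))\to\Omega^1(V^\dagger)$$
whose kernel is isomorphic to $(H^1_{\rm HK}(V^\dagger)\otimes\mathbf B_{\rm st}^+)^{N=0,\varphi=1}$. The Hyodo–Kato group is finite-dimensional with slopes $\ge0$, so *this kernel is finite-dimensional over $\mathbb Q_p$*. We shall not need to compare $\beta$ with $\omega$.

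**Proposition 3.2.2.** *For each affinoid domain $V\subset Y$, the image of $\ker\omega$ in $H^1_{\text{proét}}(V,\mathbb Q_p)$ is finite-dimensional.*

*Proof.* We may take for $V$ a connected component of a member of the Stein exhaustion. Its neighbourhoods in $Y$ define a dagger affinoid $V^\dagger$.

Let $\omega(a)=0$, and choose a polydisc $B^+\subset V$. By 3.2.1, applied to a multiple of $a$, we have $a|_B=\kappa(g)$. Then $dg=0$, so $a|_B=0$.

By functoriality, $\beta(a|_{V^\dagger})$ vanishes on a smaller polydisc. It therefore vanishes on $V^\dagger$. So $a|_{V^\dagger}$ lies in the finite-dimensional space $\ker\beta$. ∎

### 3.3. What the fundamental group sees.

**Definition 3.3.1.** A sequence $(a_n)$ in $H(Y)$ is *small* if, for each affinoid domain $V\subset Y$, the restriction $a_n|_V$ lies in $H^1(V,\mathbb Z_p)$ for almost all $n$.

**Lemma 3.3.2.**

1. *If $c_n\to0$ in $C$ and $f\in\mathcal O(Y)$, the sequence $(\kappa(c_nf))$ is small.*
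2. *If $(a_n)$ is small, the forms $\omega(a_n)$ are uniformly bounded on some polydisc in $Y$.*

*Proof.* For (1), $c_nf=\log\exp(c_nf)$ on $V$ when $n$ is large. Assertion (2) follows from 3.2.1. ∎

**Definition 3.3.3.** A $\mathbb Q_p$-linear bijection $\theta:H(Y)\to H(Y')$ is *admissible* if both $\theta$ and $\theta^{-1}$ preserve small sequences and relations of the form $\sum a_i\cup b_i=0$.

**Proposition 3.3.4.** *Let $Y\to X$ and $Y'\to X'$ be connected smooth Stein coverings, with stabilizers $U$ and $U'$. An isomorphism between $U$ and $U'$, or between their maximal Hausdorff two-step nilpotent quotients, induces an admissible bijection $H(Y)\to H(Y')$.*

*Proof.* We express both notions through homomorphisms to two-step nilpotent groups.

Let $N=\mathbb Q_p^m\times\mathbb Q_p^m\times\mathbb Q_p$ be the Heisenberg group, with product
$$(x,y,z)(x',y',z')=\Big(x+x',\ y+y',\ z+z'+\sum x_iy_i'\Big).$$
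Up to sign, $\sum_{i=1}^m a_i\cup b_i$ is the obstruction to lifting the torsor $(a_i,b_i)_i$ to $N$. The group $N$ satisfies the hypothesis of 1.3.1. So the sum vanishes if and only if $(a_i,b_i)_i:U\to\mathbb Q_p^{2m}$ lifts to a continuous homomorphism $U\to N$.

Next let $G=\bigoplus_n\mathbb Q_p/\mathbb Z_p$, a discrete union of finite groups. We claim that $(a_n)$ is small if and only if the $a_n\bmod\mathbb Z_p$ are the components of a continuous homomorphism $U\to G$.

Such a homomorphism gives a $G$-torsor. It reduces to a finite subgroup on each affinoid, so the sequence is small.

Conversely, exhaust $Y$ by connected affinoids containing the base point. On each of them, almost all the pointed torsors $a_n\bmod\mathbb Z_p$ are trivial. So they are the components of a unique pointed $G$-torsor. These $G$-torsors glue, and 1.3.1 applies. ∎

## 4. From cohomology to functions.

> ABSTRACT: An admissible bijection transports the exterior derivative of $Y$ to a map with values in the forms on $Y'$. This map obeys a Leibniz rule, whose coefficients define an isomorphism of spaces.

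### 4.1. Statement.

Let $Y,Y'$ be connected smooth Stein spaces, and let $\theta:H(Y)\to H(Y')$ be admissible. Put $R=\mathcal O(Y)$ and $R'=\mathcal O(Y')$. Define $\mathbb Q_p$-linear maps
$$\omega'=\omega\circ\theta:H(Y)\to\Omega^1(Y'),\qquad\Phi=\omega'\circ\kappa:R\to\Omega^1(Y').$$

**Theorem 4.1.1.** *Assume $\dim Y'\ge2$. There is a unique semilinear isomorphism $u:Y'\to Y$ such that*
$$\Phi(fg)=(u^*f)\,\Phi(g)+(u^*g)\,\Phi(f)\qquad(f,g\in R).$$

Together with 3.3.4, applied to the trivial coverings, this proves Theorem C.

### 4.2. Proof.

By 3.1.3 and admissibility, we have the implication
$$\sum g_i\,\omega(a_i)=0\quad\Longrightarrow\quad\sum\Phi(g_i)\wedge\omega'(a_i)=0.\tag{$*$}$$
Let $F'$ be the fraction field of $R'$, and put $\Omega'=\Omega^1(Y')\otimes_{R'}F'$. This vector space has dimension $\dim Y'\ge2$. Also $Y$ is not a point, since $H(Y')\ne0$.

**4.2.1.** *If $f\in R$ is non-constant, $\Phi$ does not vanish identically on $Cf$.*

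Suppose it does. Let $(V'_n)$ be a Stein exhaustion of $Y'$. By 3.2.2, the $\mathbb Q_p$-linear map
$$C\to H^1_{\text{proét}}(V'_n,\mathbb Q_p),\qquad c\mapsto\theta\kappa(cf)|_{V'_n},$$
has finite-dimensional image. Its kernel is therefore non-zero, and contains an element $c_n$ with $|c_n|\ge n$.

The sequence $(\theta\kappa(c_nf))$ is small, hence so is $(\kappa(c_nf))$. By 3.3.2, the forms $c_n\,df$ are uniformly bounded on a polydisc. This is impossible, since $df\neq0$.

**4.2.2.** *The forms $\Phi(f)$ span $\Omega'$.*

Let $M$ be their span, and choose $h$ with $\Phi(h)\ne0$. For $a\in H(Y)$, write $\omega(a)=\sum g_j\,dz_j$ as in 1.1.2. Apply $(*)$ to the relation
$$h\,\omega(a)-\sum hg_j\,\omega(\kappa z_j)=0.$$
We obtain
$$\Phi(h)\wedge\omega'(a)=\sum\Phi(hg_j)\wedge\Phi(z_j)\in\textstyle\bigwedge^2M.$$
It follows that $\omega'(a)\in M$. Since $\theta$ is onto, $M$ contains $df'=\omega(\kappa f')$ for every $f'\in R'$. Hence $M=\Omega'$.

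**4.2.3.** *There is a unique $\mathbb Q_p$-algebra homomorphism $\iota:R\to F'$ such that*
$$\Phi(fg)=\iota(f)\Phi(g)+\iota(g)\Phi(f).\tag{$**$}$$

Applying $(*)$ to $f\,d(f^2)-2f^2\,df=0$ gives $3\,\Phi(f)\wedge\Phi(f^2)=0$.

Let $E\subset R$ be a finite-dimensional $\mathbb Q_p$-subspace such that $\Phi(E)$ spans $\Omega'$. Choose bases of $E$ and $\Omega'$. The coordinates $\Phi_j$ of $\Phi(f)$ are linear forms in the coordinates of $f\in E$, with coefficients in $F'$. The coordinates $Q_j$ of $\Phi(f^2)$ are quadratic forms.

The identities $\Phi_jQ_k=\Phi_kQ_j$ hold at all $\mathbb Q_p$-points, so they hold as polynomials. The forms $\Phi_1,\Phi_2$ are linearly independent, hence coprime. Therefore $\Phi_1$ divides $Q_1$, and there is a unique linear form $\iota$ with $Q_j=2\iota\Phi_j$ for all $j$.

By uniqueness, these linear forms are compatible as $E$ grows. They define a $\mathbb Q_p$-linear map $\iota:R\to F'$ with
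$$\Phi(f^2)=2\iota(f)\Phi(f).$$
Polarization gives $(**)$. Taking $g=1$ and using $\Phi(1)=0$ gives $\iota(1)=1$.

Put $\varepsilon(f,g)=\iota(fg)-\iota(f)\iota(g)$. Expanding $\Phi(fgh)$ in two ways gives
$$\varepsilon(g,h)\,\Phi(f)=\varepsilon(f,g)\,\Phi(h).$$
By 4.2.2, we may choose $f$ with $\Phi(f)\notin F'\,\Phi(h)$. Thus $\varepsilon(g,h)=0$, and $\iota$ is multiplicative.

**4.2.4.** *The map $\iota$ is injective and takes values in $R'$.*

If $\iota(g)=0$, then $(**)$ shows that $\Phi$ vanishes on $g^2R$. By 4.2.1, this forces $g=0$.

Suppose $\Phi(f)\ne0$. The forms
$$\Phi(f^{n+1})=(n+1)\,\iota(f)^n\,\Phi(f)$$
are holomorphic. On a small connected affinoid $V'$, there is therefore a non-zero $s\in\mathcal O(V')$ with $s\,\iota(f)^n\in\mathcal O(V')$ for all $n$. The ring $\mathcal O(V')$ is a noetherian normal domain, so $\iota(f)\in\mathcal O(V')$.

The functions with $\Phi(f)\ne0$ generate $R$ additively. Hence $\iota(R)\subset R'$.

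**4.2.5.** *The map $\iota:R\to R'$ is bijective.*

Suppose $\sum g_i\,\omega(a_i)=0$. Apply $(*)$ to this relation and to its multiple by $h\in R$. Using $(**)$, we find
$$\Phi(h)\wedge\sum\iota(g_i)\,\omega'(a_i)=0\qquad\text{for all }h.$$
By 4.2.2, the sum is zero.

Since $\omega(H(Y))$ generates $\Omega^1(Y)$, there is an $\iota$-semilinear map
$$T:\Omega^1(Y)\to\Omega^1(Y'),\qquad T\omega=\omega'.$$
Its image spans $\Omega'$ and $\iota$ is injective, so $\dim Y\ge2$. The same construction therefore applies to $\theta^{-1}$. It gives maps $\iota'$ and $T'$ in the opposite direction.

The composite $T'T$ is $\iota'\iota$-semilinear and fixes every $df$. Applying it to $d(f^2)=2f\,df$ shows that $\iota'\iota(f)=f$ for non-constant $f$. By additivity this holds for all $f$. Symmetrically, $\iota\iota'=\mathrm{id}$.

**4.2.6.** *The map $\iota$ restricts to a continuous automorphism $\sigma$ of $C$.*

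The values of a non-constant function $f$ contain a disc, hence a root of some non-zero $P\in\mathbb Q_p[t]$. Then $P(f)$ is neither zero nor invertible. So $C$ is the largest subfield of $R$ containing $\mathbb Q_p$, and likewise for $R'$. Therefore $\iota(C)=C$.

Choose $f$ with $\Phi(f)\ne0$, and let $c_n\to0$ in $C$. By 3.3.2 and admissibility, the forms
$$\Phi(c_nf)=\sigma(c_n)\Phi(f)$$
are uniformly bounded on a polydisc. Thus the $\mathbb Q_p$-linear map $\sigma$ sends null sequences to bounded sequences. It is continuous.

**4.2.7.** *The map $\iota$ comes from a semilinear isomorphism.*

After base change along $\sigma$, we may assume that $\iota$ is $C$-linear. Embed $Y$ in $\mathbb A^k$, and put
$$u=(\iota z_1,\dots,\iota z_k):Y'\to\mathbb A^k.$$

Let $y'\in Y'(C)$ and $c=u(y')$. Every entire function on $\mathbb A^k$ can be written $g=g(c)+\sum(z_j-c_j)g_j$, with $g_j$ entire. Hence $\iota(g|_Y)(y')=g(u(y'))$. Since $Y'$ is reduced, $\iota(g|_Y)=g\circ u$.

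So $u$ factors through $Y$, and $u^*=\iota$. The same argument for $\iota^{-1}$ gives the inverse of $u$. Uniqueness of $u$ follows from that of $\iota$. This proves 4.1.1. ∎

## 5. Descent and applications.

> ABSTRACT: The isomorphisms of section 4 are functorial in the covering, so they descend to the base. We then compute outer automorphism groups.

### 5.1. Proof of Theorem A.

**5.1.1.** By 2.4.1, both $X$ and $X'$ have connected Stein coverings. An isomorphism $\alpha:\pi_1^{\rm et}(X')\to\pi_1^{\rm et}(X)$ gives an equivalence $Y\mapsto Y'$ between their disjoint unions of étale coverings.

Call a connected covering $Y$ *large* if both $Y$ and $Y'$ are Stein. By Theorem B, a connected covering which dominates a large one is large.

Large coverings exist. Take a component of the fibre product of a Stein covering of $X$ with the covering corresponding to a Stein covering of $X'$, and apply Theorem B on both sides. Taking further fibre products shows that every connected covering is dominated by a large one.

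**5.1.2.** Let $Y$ be large. By 3.3.4, $\alpha$ induces an admissible bijection $\theta_Y:H(Y)\to H(Y')$. It does not depend on the chosen point of the fibre, because the identification in 1.3.1 is compatible with conjugation.

Theorem 4.1.1, applied to $\theta_Y^{-1}$, shows that $\dim Y'=\dim Y\ge2$. Applied to $\theta_Y$, it then gives a semilinear isomorphism $u_Y:Y'\to Y$.

Let $m:Z\to Y$ be a morphism of large coverings, and let $m':Z'\to Y'$ correspond to it. Then $\theta_Zm^*=m'^*\theta_Y$, so $\Phi_Zm^*=m'^*\Phi_Y$. The identity $\Phi(f^2)=2(u^*f)\Phi(f)$ gives
$$u_Z^*m^*f=m'^*u_Y^*f$$
whenever $\Phi_Y(f)\ne0$, and hence for all $f$ by additivity. Therefore
$$m\circ u_Z=u_Y\circ m'.$$
In particular, all the $u_Y$ are semilinear over the same automorphism of $C$.

**5.1.3.** Fix a large covering $Y$. The components $Z$ of $Y\times_XY$ are large. The $u_Z$ form an isomorphism
$$Y'\times_{X'}Y'\longrightarrow Y\times_XY$$
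compatible with $u_Y$ under both projections.

Morphisms descend along surjective étale maps [B2, 4.1.3]. So $u_Y$ and its inverse descend, and give a semilinear isomorphism $u:X'\to X$. Any two large coverings are dominated by a third, so every $u_Z$ lies over $u$.

We have obtained isomorphisms $Z'\simeq u^*Z$, natural in the large covering $Z$. Every connected covering is a quotient of a large one by an equivalence relation whose components are large. So these isomorphisms extend naturally to all coverings. On fibres they give an étale path through which $\alpha=u_*$.

**5.1.4.** Suppose that a semilinear isomorphism $v$, together with an étale path, induces $\alpha$. Then $v$ lifts to isomorphisms $v_Y:Y'\to Y$ with $\theta_Y=v_Y^*$.

By functoriality of 3.1.1, we have
$$\Phi_Y(f)=\lambda\,d(v_Y^*f),$$
where $\lambda\in\mathbb Z_p^\times$ accounts for the action on our generator of $\mathbb Z_p(1)$. So $v_Y$ satisfies the Leibniz rule of 4.1.1. By uniqueness, $v_Y=u_Y$, and hence $v=u$. ∎

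### 5.2. Outer automorphisms.

**Corollary 5.2.1.** *For $X$ as in Theorem A, the group $\pi_1^{\rm et}(X)$ has trivial centre, and its outer automorphism group is the group of semilinear automorphisms of $X$. If $X$ is defined over $\mathbb Q_p$, then*
$$\mathrm{Out}\,\pi_1^{\rm et}(X)=\mathrm{Aut}_C(X)\rtimes\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p).$$

*Proof.* Only the assertion about the centre remains. A central element is an étale path through which $v=\mathrm{id}$ induces $\alpha=\mathrm{id}$. By 5.1.4, it acts trivially on every large covering, so it is trivial. ∎

**Examples 5.2.2.**

(i) For $\mathbb P^n$ with $n\geq2$, this is the formula of the introduction.

(ii) Let $X$ be a connected smooth projective variety of dimension $\ge2$, defined over $\mathbb Q_p$, with no non-trivial automorphism over $C$. Then
$$\mathrm{Out}\,\pi_1^{\rm et}(X)=\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p).$$
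This describes the local Galois group by the coverings of a single variety. André sought such geometric descriptions through temperate groups [A, III.2.3], [A′].

(iii) The Drinfeld space $\Omega^d$ is Stein, and its automorphism group over $C$ is $\mathrm{PGL}_{d+1}(\mathbb Q_p)$ [B3]. For $d\ge2$,
$$\mathrm{Out}\,\pi_1^{\rm et}(\Omega^d)=\mathrm{PGL}_{d+1}(\mathbb Q_p)\times\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p).$$

**Corollary 5.2.3.** *Let $K/\mathbb Q_p$ be finite, and let $X_0,X_0'$ be smooth, projective, geometrically connected $K$-varieties of dimension $\ge2$. Then $K$-isomorphisms $X_0'\to X_0$ correspond bijectively to $\mathrm{Gal}(\overline K/K)$-equivariant outer isomorphisms between the groups $\pi_1^{\rm et}$ of their analytifications over $C$.*

*Proof.* An equivariant outer isomorphism comes from a unique $u$, semilinear over some $\sigma$. By uniqueness, $u$ commutes with $\mathrm{Gal}(\overline K/K)$. So $\sigma$ centralizes an open subgroup of $\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$, which forces $\sigma=1$ [M2, 1.1.1].

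By GAGA, $u$ is a Galois-invariant $C$-point of the $K$-scheme of isomorphisms. Since $C^{\mathrm{Gal}(\overline K/K)}=K$, it is a $K$-point. ∎

### 5.3. Conclusion and vista.

The Gross–Hopkins mapping supplies coverings with many functions. The logarithm records these functions as characters of the fundamental group, and the cup product records their multiplication.

The argument needs non-zero $2$-forms, so it does not treat curves. It also uses the surjectivity of $\theta$ in 4.2.2, so we make no claim about general homomorphisms of fundamental groups. For non-proper algebraic varieties, it is the analytic space that is recovered.
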